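\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\dfn}[1]{\textbf{\textit{#1}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\origin}{\mathbf{o}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\dH}{d_{\HH}}

\title{\textsc{Nearly perfect invariant packings\\ of hyperbolic groups and symmetric spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study invariant random packings by balls of large radius $R$ in spaces of exponential growth. Greedy constructions guarantee only a density that is exponentially small in $R$. We show that the optimal density is bounded away from $0$ in every non-elementary hyperbolic group and in every rank-one symmetric space of noncompact type. It decays at most polynomially in symmetric spaces of any rank and in groups with rapid decay. The first result rests on an invariant local lemma in which a variable may occur in arbitrarily many constraints. The second follows from an invariant form of Wilf's theorem: a graph whose adjacency operator has norm $\Lambda\ge2$ has an automorphism-invariant random proper coloring with $O(\Lambda\log\Lambda)$ colors.
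\end{abstract}

\tableofcontents

\bigskip
\begin{quote}
``No room! No room!'' they cried out when they saw Alice coming. ``There's \emph{plenty} of room!'' said Alice indignantly.

\smallskip
--- \textit{Alice's Adventures in Wonderland}, Lewis Carroll
\end{quote}

\section{Introduction}

The sphere-packing problem is as old as Kepler. In a space of exponential growth, even its formulation needs care, because the boundary of a large ball is not negligible. The standard formulation is due to Bowen and Radin \cite{BR}. The \dfn{optimal packing density} $\Delta_X(R)$ of a symmetric space $X$ is the supremum, over isometry-invariant random packings by balls of radius $R$, of the probability that the origin $\origin$ is covered.

For upper bounds, see \cite{Bor,CZ,Wac}. The classical lower bound is the covering bound $\Vol(B_R)/\Vol(B_{2R})$. For real hyperbolic spaces $\HH_d$ of high dimension, \cite{FKLP} improves it by a factor of order $d(R+\log d)$. Both lower bounds decay exponentially in $R$, although triangle groups do much better in $\HH_2$. Here, we remove the exponential loss in every symmetric space of noncompact type and in large classes of groups.

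\paragraph{Voronoi tessellations of low intensity.}
A dense packing by large balls is a point process of low intensity whose Voronoi cells are nearly round. D'Achille, Curien, Enriquez, Lyons and \"Unel \cite{DCELU} showed that Poisson--Voronoi tessellations of $\HH_d$ have a nontrivial limit at low intensity, governed by a Poisson process of horospheres. See \cite{BCP,FMW} for uses of this phenomenon on surfaces and in higher rank.

Poisson cells are far from round. If their mean volume is $\Vol(B_R)$, then the largest ball about a typical nucleus that fits in its cell has radius only $R/2+O(1)$. Equivalently, a typical ball of radius $R$ overlaps exponentially many others. However, these overlaps are arranged in an almost treelike way. This lets us resolve them by coloring, so we state our results first for colorings.

\paragraph{Invariant colorings of graphs.}
Lyons and Schramm asked how many colors an invariant random proper coloring of a Cayley graph requires; see \cite[Section 5]{LN}. The general upper bounds known to us are in terms of the degree, as in the invariant Brooks theorem of \cite{CMT}. Without invariance, Wilf's theorem \cite{Wilf} says that $\Lambda+1$ colors suffice, where $\Lambda$ is the norm of the adjacency operator. In a regular nonamenable graph, $\Lambda$ can be of the order of the square root of the degree.

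\begin{thm}[\textsc{Spectral bound}]\label{t.wilf}
Let $\GG$ be a countable graph of bounded degree with at least one edge, and let $\Lambda$ be the norm of its adjacency operator on $\ell^2$. Then $\GG$ has an automorphism-invariant random proper coloring with at most $5\Lambda(\log_2\Lambda+5)$ colors.
\end{thm}

Such colorings cannot in general be factors of i.i.d. On the $k$-regular tree, $\Lambda=2\sqrt{k-1}$, whereas a factor of i.i.d.\ needs at least order $k/\log k$ colors \cite[Section 5]{LN}.

\paragraph{Hyperbolic groups.}
For packings in hyperbolic groups, we obtain the exact order of magnitude. We write $B(x,r)$ for the closed ball.

\begin{thm}[\textsc{Nearly perfect colorings}]\label{t.hyp}
Let a non-elementary hyperbolic group $\Gamma$ act properly and cocompactly by isometries on a proper geodesic space $X$, and let $V:=\Gamma\origin$. There is $C<\infty$ such that for every $R\ge0$, there is a random coloring of $V$ with at most
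\[
C\,|V\cap B(\origin,R)|
\]
colors in which distinct points of the same color are more than $2R$ apart. Its law is invariant under all isometries of $V$.
\end{thm}

The points of $V\cap B(\origin,R)$ need distinct colors, so only the constant can be improved. A uniformly chosen color class is an invariant random code that attains the Hamming bound up to the factor $C$. The theorem applies to every word metric on $\Gamma$, and to the universal cover of every closed negatively curved manifold. Groups with property (T) are included.

\begin{thm}[\textsc{Packings of symmetric spaces}]\label{t.sym}
Let $X$ be a symmetric space of noncompact type, and let $b$ be the number of its indivisible positive restricted roots. There is $c>0$ such that for all $R\ge1$,
\begin{itemize}
\item $\Delta_X(R)\ge c\,R^{-b-1}$; and
\item $\Delta_X(R)\ge c$ if $X$ is a real, complex, quaternionic or octonionic hyperbolic space.
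\end{itemize}
\end{thm}

Thus, in rank one, there are invariant Voronoi tessellations in which every cell contains the ball of radius $R$ about its nucleus, while the mean cell volume is $O(\Vol(B_R))$. We also obtain:
\begin{itemize}
\item polynomial bounds for all groups with rapid decay, such as mapping class groups (Corollary~\ref{c.rd});
\item invariant horoball packings of positive density in all non-elementary hyperbolic groups (Corollary~\ref{c.horo}).
\end{itemize}

Several ingredients are classical. Our basic random coloring is a Markov chain indexed by a tree. Bounding numbers of cycles by an operator norm is familiar from the study of nonuniqueness in percolation \cite[Chapter 7]{LP}. The local lemma was used to destroy cycles in \cite{AMR}, and for repeated splitting in \cite{Alon}. For its relation to cluster expansions, see \cite{SS}. Our merging of convex hulls resembles the rectangle process of bootstrap percolation \cite{AL}, and Lemma~\ref{l.hull} is in the spirit of \cite{BE}. The main new tool is Proposition~\ref{p.lll}, a local lemma whose hypotheses do not limit the number of constraints that involve a given variable.

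Section~\ref{s.abstract} treats general graphs and proves Theorem~\ref{t.wilf}. Section~\ref{s.lll} proves the local lemma, which is iterated in Section~\ref{s.iter} to give Theorem~\ref{t.hyp}. The applications, including Theorem~\ref{t.sym}, are in Section~\ref{s.appl}. We end with open questions in Section~\ref{s.open}.

\section{Abstract coloring results}\label{s.abstract}

\subsection{Gluing colorings along blocks}

All cycles are simple. The \dfn{blocks} of a graph are its maximal $2$-connected subgraphs, its bridges and its isolated vertices. Two distinct edges lie in the same block iff they lie on a common cycle, and the same holds for two nonadjacent vertices. The incidence graph of blocks and vertices is a forest.

Let $\GG$ be a locally finite graph whose blocks are finite and $Q$-colorable. A finite connected union of blocks can be enlarged to any larger one by adding blocks one at a time, each meeting the current union in a single vertex. By symmetry of the colors, all proper $Q$-colorings of the current union have the same number of extensions to the new block. Hence the uniform laws on the proper $Q$-colorings of these unions are consistent. Coloring the components of $\GG$ independently, we obtain a law $\nu$ on proper $Q$-colorings of $\GG$, the \dfn{free coloring}. It is preserved by graph isomorphisms.

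Call an event or a function \dfn{symmetric} if it is invariant under permutations of the colors.

\begin{lem}[\textsc{Independence}]\label{l.indep}
Let $T_1,\dots,T_k$ be finite sets of vertices. Add to $\GG$ new vertices $t_1,\dots,t_k$, with $t_i$ adjacent to the points of $T_i$. Suppose that no cycle contains two of the $t_i$. If $E_i$ is a symmetric event determined by the colors on $T_i$, then $E_1,\dots,E_k$ are independent under $\nu$.
\end{lem}

\begin{proof}
Choose a finite set $W\supseteq\bigcup T_i$ that meets each component of $\GG$ in a connected union of blocks or not at all. On $W$, the law $\nu$ is that of independent uniform colors conditioned to be proper.

Consider the enlarged graph on $W\cup\{t_1,\dots,t_k\}$. None of its blocks contains two of the $t_i$. For each $i$, merge the blocks containing $t_i$ into one piece, and regard each remaining block as a piece. The incidence graph of the pieces with $W$ is still a forest.

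Let $F_\pi$ be a symmetric function of the colors in the piece $\pi$. For independent uniform colors, $\EE\prod_\pi F_\pi=\prod_\pi\EE F_\pi$. Indeed, some piece shares at most one vertex with the others, and the conditional expectation of a symmetric function given one color is constant, so we may remove the pieces one by one.

Take $F_\pi$ to be the indicator that the edges of $\GG$ in $\pi$ are properly colored. For $I\subseteq\{1,\dots,k\}$, multiply it by $\mathbf 1_{E_i}$ when $t_i\in\pi$ and $i\in I$. Dividing the two resulting identities shows that $\nu(\bigcap_{i\in I}E_i)=\prod_{i\in I}\nu(E_i)$.
\end{proof}

\subsection{The spectral bound}

We use the theorem of Moser and Tardos \cite{MT}; see \cite{Ber} for countable systems. Consider independent variables and events $Z$, each determined by finitely many of them. Suppose that there are $x_Z\in[0,1)$ with
\begin{equation}\label{e.mt}
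\PP(Z)\le x_Z\prod_{Z'}(1-x_{Z'}),
\end{equation}
where the product is over the other events that share a variable with $Z$. In successive rounds, resample the variables of a family of currently occurring events that have pairwise disjoint sets of variables. The theorem says that $Z$ is resampled at most $x_Z/(1-x_Z)$ times in expectation.

\begin{proof}[Proof of Theorem~\ref{t.wilf}]
Note that $\Lambda\ge1$. Put $Q:=\lceil4\Lambda\rceil$ and $D:=\lceil\log_2Q\rceil+1$. Give the vertices independent uniform colors in $\{1,\dots,Q\}$. A cycle $Z$ of length $n>D$ is monochromatic with probability $Q^{1-n}$. Set $x_Z:=2^nQ^{1-n}$. At most $\Lambda^n$ cycles of length $n$ pass through a vertex $v$, so
\[
\sum_{Z\ni v}x_Z\le\sum_{n>D}Q\,(2\Lambda/Q)^n\le Q\,2^{-D}\le\tfrac12 .
\]
Thus $\prod_{Z\ni v}(1-x_Z)\ge1/2$ for every $v$, and \eqref{e.mt} holds.

In round $k$, resample a maximal vertex-disjoint family of monochromatic cycles with lengths in $(D,k]$. Each such cycle meets boundedly many others, so the family can be chosen equivariantly by the greedy algorithm with i.i.d.\ priorities. Each vertex is resampled at most once in expectation, so the colors stabilize a.s. The limit is invariant. It has no monochromatic cycle of length more than $D$, since otherwise some vertex of that cycle would be resampled in every late round.

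Let $\GG'$ consist of all vertices and the monochromatic edges. Its blocks have diameter at most $D$, so they are finite. Every nonempty finite subgraph of $\GG'$ has a vertex of degree at most $D-1$, since otherwise an endpoint of a longest path would lie on a cycle of length more than $D$. Hence the blocks are $D$-colorable. Pair the first coloring with the free $D$-coloring of $\GG'$. The result is invariant, is proper on $\GG$, and uses $QD\le5\Lambda(\log_2\Lambda+5)$ colors.
\end{proof}

\section{A local lemma on hyperbolic spaces}\label{s.lll}

\subsection{Background on hyperbolic spaces}

Let $X$ and $V$ be as in Theorem~\ref{t.hyp}. A hyperbolic geodesic space of bounded growth at some scale is roughly similar to a convex subset of some $\HH_d$ \cite[Theorem 1.1]{BS}. Thus, after rescaling $d_X$, there are a map $x\mapsto\bar x$ from $V$ to $\HH_d$, with $d\ge2$, and a constant $E$ such that
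\[
|\dH(\bar x,\bar y)-d_X(x,y)|\le E,
\]
and every point of every segment $[\bar x,\bar y]$ is within $E$ of the image of $V$. This map need not be equivariant; we use it only for estimates. By \cite{Coo}, there are $h>0$ and $A_0$ with
\begin{equation}\label{e.growth}
A_0^{-1}e^{hr}\le|V\cap B(x,r)|\le A_0e^{hr}\qquad(x\in V,\ r\ge0).
\end{equation}
Throughout this section, $C,C_0,C_1,\dots$ depend only on $X$ and $V$.

We use the following facts about $\HH_d$, where $\delta$ is an absolute constant.
\begin{enumerate}[label=(H\arabic*)]
\item Each side of a geodesic $n$-gon lies within $(n-2)\delta$ of the union of the other sides.
\item Suppose that $\dH(o,y')\le\dH(o,y)$. If $z\in[y,o]$ and $\dH(y,z)\le\dH(y,y')/2$, then $z$ is within $\delta$ of the point of $[y,y']$ at the same distance from $y$.
\item Suppose that $p,p'$ are within $s$ of a closed convex set $H$. If $z\in[p,p']$ is at distance at least $t$ from both $p$ and $p'$, then $\dH(z,H)\le(s-t)^++4\delta$.
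\item For every $m>0$, there is a partition of $\HH_d$ into sets of diameter at most $C_0m$, each of one of $C_0$ types, such that distinct sets of the same type are more than $30m$ apart.
\end{enumerate}
The first two express thinness of triangles. The third is (H1) for the quadrilateral formed by $p,p'$ and their projections to $H$. The last is finiteness of the Assouad--Nagata dimension \cite{LS}.

Normalize the invariant measure on the hyperplanes of $\HH_d$ so that those meeting a segment have measure equal to its length. For a compact convex set $H$, let $w(H)$ be the measure of the hyperplanes that meet $H$.

\begin{lem}[\textsc{Size of convex hulls}]\label{l.hull}
For nonempty compact convex sets $H,H'$, we have
\[
w\bigl(\mathrm{conv}(H\cup H')\bigr)\le w(H)+w(H')+\dH(H,H').
\]
A subset of $H$ with pairwise distances at least $5$ has at most $1+Cw(H)$ points.
\end{lem}

\begin{proof}
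A hyperplane that misses $H$, $H'$ and a shortest segment between them has all three sets on one side, so it misses the hull.

Let $z_0,\dots,z_k\in H$ have pairwise distances at least $5$. For $i\ge1$, consider the hyperplanes that cross $[z_0,z_i]$ within distance $1$ of $z_i$, at an angle of at least $\pi/4$. Their measure is a positive constant. By the formula for the angle of parallelism, the projection of $z_0$ to such a hyperplane is within $1$ of the crossing point, and hence within $2$ of $z_i$. These $k$ families are therefore disjoint.
\end{proof}

\subsection{Statement of the local lemma}

A set is \dfn{$r$-separated} if its distinct points are more than $r$ apart.

\begin{prop}[\textsc{Invariant local lemma}]\label{p.lll}
There is $C_1$ such that for every integer $K\ge1$, there are $\sigma,\varepsilon,m_0>0$ with the following property. Let $m\ge m_0$ and $\rho\ge\sigma$, and let $Q>K$ be an integer. Let $P\subseteq V$ be $2\rho$-separated, and let $\GG$ be a graph on $P$ such that
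\begin{enumerate}[label=\textup{(\alph*)}]
\item the endpoints of each edge are at distance at most $2\rho+\varepsilon m$; and
\item for each $x\in V$, at most $K$ edges have both endpoints in $B(x,\rho+m)$.
\end{enumerate}
Let $(r_i,N_i,M_i)$ be finitely many triples, with $r_i\le\rho+5m$ and $N_i,M_i\in\mathbb N$, such that $|P\cap B(x,r_i)|\le N_i$ for all $x\in V$ and
\begin{equation}\label{e.small}
\sum_iQ\cdot\PP\Bigl[\Bin\Bigl(N_i,\frac1{Q-K}\Bigr)\ge M_i\Bigr]\le e^{-C_1m}.
\end{equation}
Then $\GG$ has a random proper $Q$-coloring in which, for all $x\in V$ and all $i$, no color occurs more than $M_i$ times in $B(x,r_i)$. Its law is a measurable function of $(P,\GG)$, equivariant under the isometries of $V$.
\end{prop}

Two features matter for us: \eqref{e.small} does not involve $\rho$, and $C_1$ does not depend on $K$. The proof occupies the rest of this section. We take
\[
\kappa:=(2K+3)\delta,\qquad\sigma:=\kappa+E,\qquad\varepsilon:=\frac1{200(K+2)},
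\]
and assume throughout that $m$ is large in terms of $K$.

\paragraph{Bodies and links.}
The \dfn{body} $b_a$ of $a\in P$ is the closed ball of radius $\rho-\sigma$ about $\bar a$ in $\HH_d$. Distinct bodies are more than $2\kappa\ge10\delta$ apart. Also,
\begin{equation}\label{e.near}
d_X(a,x)\le\rho+5m\quad\Longrightarrow\quad\dH(\bar x,b_a)\le6m .
\end{equation}
The \dfn{link} of an edge $aa'$ is the part of $[\bar a,\bar a']$ between the two bodies. Its length is at most $2\varepsilon m$. We claim that
\begin{equation}\label{e.links}
\text{a ball of radius $m/4$ in $\HH_d$ meets at most $K$ links.}
\end{equation}
Indeed, if one link meets the ball at $z$, choose $x\in V$ with $\dH(z,\bar x)\le E$. Every edge whose link meets the ball has its endpoints within $\rho+2\varepsilon m+m/2+2E\le\rho+m$ of $x$, so (b) applies.

\paragraph{Cells and polymers.}
Pull back the partition in (H4) to $V$, and call its nonempty parts \dfn{cells}. By \eqref{e.growth}, a cell has at most $e^{C_2m}$ points. Mark one point in each cell.

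Put $s:=(C_0+6)m$. For a nonempty finite set $\gamma$ of cells, define:
\begin{itemize}
\item $H_\gamma\subset\HH_d$, the convex hull of the images of its marked points;
\item $U_\gamma$, the closed $s$-neighborhood of $H_\gamma$, which we call its \dfn{hub};
\item $T_\gamma$, the set of $a\in P$ within distance $\rho+5m$ of a cell of $\gamma$.
\end{itemize}
Hubs are convex. By \eqref{e.near}, $b_a$ meets $U_\gamma$ whenever $a\in T_\gamma$. Say that $\gamma$ and $\gamma'$ are \dfn{compatible} if their hubs are more than $m$ apart.

Define \dfn{polymers} recursively: a single cell is a polymer, and so is the union of two disjoint incompatible polymers. By induction, a polymer that is contained in a union of pairwise compatible sets is contained in one of them. Therefore every finite set of cells has a unique partition into pairwise compatible polymers, obtained by merging incompatible parts as long as possible.

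\subsection{Cycles are short}

Given pairwise compatible $\gamma_1,\dots,\gamma_k$, where $k\ge0$, form $\GG^+$ by adding to $\GG$ vertices $t_1,\dots,t_k$, with $t_i$ adjacent to $a$ when $b_a$ meets $U_{\gamma_i}$.

\begin{lem}[\textsc{Treelike structure}]\label{l.cycles}
Each block of $\GG$ has at most $K$ edges. No cycle of $\GG^+$ contains two of the $t_i$.
\end{lem}

\begin{proof}
Consider a cycle of $\GG^+$ that has no chord at any of its vertices $t_i$. We turn it into a closed geodesic polygon.
\begin{itemize}
\item An edge of $\GG$ on the cycle gives its link.
\item A vertex $t_i$ with neighbors $a,a'$ on the cycle gives a \emph{hub side}, from a point of $b_a\cap U_{\gamma_i}$ to a point of $b_{a'}\cap U_{\gamma_i}$.
\item A vertex $a\in P$ gives a \emph{body side}, joining the two points chosen in $b_a$.
\end{itemize}
Slide each endpoint of a hub side along the adjacent body side to the last point that lies in the hub. As there are no chords at the $t_i$, each body side then avoids the hubs of the cycle, except possibly at its endpoints.

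We claim that the polygon has diameter at most $m/4$. Otherwise, it has a point $o$ such that a farthest point $y$ from $o$ satisfies $\dH(o,y)>m/4$. We may take $y$ to be a vertex. Follow the polygon from $y$ in both directions, up to the first points $y_+$ and $y_-$ at distance $m/4$ from $y$. The two arcs have no side in common, since otherwise $o$ would lie in $[y_+,y_-]\subset B(y,m/4)$.

The ball $B(y,m/4)$ meets at most $K$ links and at most one hub. Body sides alternate with the other sides, so each arc has at most $2K+3$ sides. Together, the arcs have at most $4K+8$ corners, counting $y$ and $y_\pm$. Since $(4K+8)\cdot6\varepsilon m<m/8$, there is $z\in[y,o]$ with $\dH(y,z)\le m/8$ that is more than $3\varepsilon m$ from every corner.

By (H2) and then (H1), the two arcs contain points $z_+$ and $z_-$ within $\kappa$ of $z$. Each of these is more than $2\varepsilon m$ from both ends of its side, so neither side is a link. They are not both body sides, because bodies are more than $2\kappa$ apart. They are not both hub sides either. Thus one point, say $z_+$, lies on the hub side of some $\gamma_i$, and $z_-$ is an interior point of a body side. By (H3),
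\[
\dH(z_-,H_{\gamma_i})\le s-2\varepsilon m+4\delta+2\kappa\le s .
\]
So $z_-\in U_{\gamma_i}$, a contradiction. This proves the claim.

Fix an edge in a block of $\GG$. Every other edge of the block lies on a cycle with it. By the claim for $k=0$, all their links lie in one ball of radius $m/4$, and \eqref{e.links} gives the first assertion.

Finally, suppose that some cycle contains two of the $t_i$, and take a shortest one. A chord at some $t_i$ would split it into two shorter cycles through $t_i$, one of which contains another $t_j$. Hence there is no such chord. But its polygon meets two hubs, so it has diameter more than $m$, contradicting the claim.
\end{proof}

Replace each block of $\GG$ by a complete graph, and let $\nu$ be the free $Q$-coloring of the result. The new edges join vertices that already share a block of $\GG^+$, so they do not change the vertex sets of its blocks. Lemmas~\ref{l.indep} and~\ref{l.cycles} therefore give:
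\begin{equation}\label{e.indep}
\parbox{.85\textwidth}{if $\gamma_1,\dots,\gamma_k$ are pairwise compatible, then symmetric events determined by the colors on $T_{\gamma_1},\dots,T_{\gamma_k}$, respectively, are independent under $\nu$.}
\end{equation}
Moreover, $\nu$ can be sampled block by block and one vertex at a time, each color being uniform among at least $Q-K$ choices. Consequently:
\begin{equation}\label{e.dom}
\parbox{.85\textwidth}{for a finite set $T\subseteq P$ and prescribed colors $(c_a)_{a\in T}$, the indicators that $a$ has color $c_a$ are stochastically dominated by independent Bernoulli variables with parameter $1/(Q-K)$.}
\end{equation}

\subsection{Counting and weighing polymers}

\begin{lem}[\textsc{Number of polymers}]\label{l.count}
At most $|\gamma_0|e^{C_3mn}$ polymers with $n$ cells are incompatible with a given polymer $\gamma_0$.
\end{lem}

\begin{proof}
Fix a maximal $1$-separated set $\mathcal N\subset\HH_d$. Joining its points at distance at most $3$ gives a graph of bounded degree. For a polymer $\gamma$ with $n$ cells, the set $\mathcal N(\gamma)$ of points of $\mathcal N$ within $1$ of $H_\gamma$ is connected in this graph. Lemma~\ref{l.hull} and induction give $w(H_\gamma)\le(2s+m)(n-1)$. The second part of that lemma then gives $|\mathcal N(\gamma)|\le Cmn$.

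If $\gamma$ is incompatible with $\gamma_0$, then $\mathcal N(\gamma)$ has a point within $2s+m+2$ of $\mathcal N(\gamma_0)$. There are at most $|\gamma_0|e^{Cm}$ choices for this point, and then at most $e^{Cmn}$ choices for the connected set $\mathcal N(\gamma)$. Finally, at most $Cmn$ points of $V$ have images within $1$ of $\mathcal N(\gamma)$, and the marked points of $\gamma$ form a subset of these.
\end{proof}

We now fix
\[
C_1:=C_2+C_0(C_3+2),\qquad\theta:=e^{-(C_3+2)m}.
\]
Call $x\in V$ \dfn{bad} if, for some $i$, some color occurs more than $M_i$ times in $B(x,r_i)$. This event is symmetric.

\begin{lem}[\textsc{Probability of many bad cells}]\label{l.weight}
For every finite set $\gamma$ of cells, the $\nu$-probability that each cell of $\gamma$ contains a bad point is at most $\theta^{|\gamma|}$.
\end{lem}

\begin{proof}
Choose $k\ge|\gamma|/C_0$ cells of $\gamma$ of the same type. There are at most $e^{C_2mk}$ ways to pick one point in each. It suffices to show that any such points $x_1,\dots,x_k$ are all bad with probability at most $e^{-C_1mk}$.

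Order the points by increasing $\dH(\bar x_1,\bar x_j)$. For $j\ge2$, let $z_j\in[\bar x_j,\bar x_1]$ be at distance $10m$ from $\bar x_j$. Suppose that $a\in P$ is within $\rho+5m$ of both $x_j$ and $x_l$, where $l<j$. Since $\dH(\bar x_j,\bar x_l)>30m$, (H2) puts $z_j$ within $\delta$ of a point of $[\bar x_j,\bar x_l]$ that is at least $10m$ from both ends. By \eqref{e.near} and (H3), $\dH(z_j,b_a)\le5\delta$. For given $j$, this holds for at most one $a$.

Remove that point, if it exists, from $P\cap B(x_j,\rho+5m)$. The resulting sets $T_1,\dots,T_k$ are disjoint. If $x_j$ is bad, then for some index $i_j$ and color $c_j$, at least $M_{i_j}$ points of $T_j\cap B(x_j,r_{i_j})$ have color $c_j$. Sum over all choices of $(i_j,c_j)_{j\le k}$ and apply \eqref{e.dom}. The result is at most the $k$th power of the left-hand side of \eqref{e.small}.
\end{proof}

\subsection{Conditioning on infinitely many constraints}

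\begin{proof}[Proof of Proposition~\ref{p.lll}]
For finite $S\subset V$, let $\mathcal A_S$ be the event that no point of $S$ is bad. We show that $\nu(\mathcal A_S)>0$, and that $\nu(\,\cdot\mid\mathcal A_S)$ converges weakly as $S\uparrow V$ to a limit that does not depend on the exhaustion. This suffices: the limit is carried by proper colorings without bad points. It is measurable and equivariant because the conditioned laws involve neither the embedding nor the cells.

Call a cell \emph{$S$-bad} if it contains a bad point of $S$. For a polymer $\gamma$, put
\[
u_S(\gamma):=(-1)^{|\gamma|}\,\nu(\text{all cells of $\gamma$ are $S$-bad}).
\]
Only finitely many of these weights are nonzero. By inclusion--exclusion, the unique partition into polymers, and \eqref{e.indep},
\[
\nu(\mathcal A_S)=Z_S:=\sum_{\{\gamma_1,\dots,\gamma_k\}}\ \prod_{j}u_S(\gamma_j),
\]
where the sum is over families of pairwise compatible polymers. Let $Z_S(\gamma)$ be the same sum restricted to polymers compatible with $\gamma$.

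By Lemma~\ref{l.weight}, $|u_S(\gamma)|\le\theta^{|\gamma|}$. By Lemma~\ref{l.count}, for every polymer $\gamma$,
\begin{equation}\label{e.kp}
\sum_{\gamma'\text{ incompatible with }\gamma}\theta^{|\gamma'|}e^{|\gamma'|}\le|\gamma|\sum_{n\ge1}e^{(1-2m)n}\le|\gamma| .
\end{equation}
This is the condition of the Koteck\'y--Preiss theorem \cite{KP}; see also \cite{Uel}. The theorem gives $Z_S\ne0$. It also expresses $\log(Z_S(\gamma)/Z_S)$ as a power series in the weights whose coefficients depend only on the compatibility relation. The sum of the absolute values of its terms, evaluated at the weights $\theta^{|\gamma'|}$, is at most $|\gamma|$.

Each $u_S(\gamma')$ is eventually constant as $S\uparrow V$. By dominated convergence, $Z_S(\gamma)/Z_S$ has a limit that does not depend on the exhaustion. Also, $|Z_S(\gamma)/Z_S|\le e^{|\gamma|}$.

The conditioned laws are invariant under permutations of the colors, so it is enough to prove convergence for a symmetric event $F$ that depends on finitely many vertices. Since $X$ is geodesic and $V$ is cobounded, the incompatibility graph on single cells is connected. Hence there is a polymer $\gamma_0$ whose cells contain these vertices.

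Expand $\mathbf 1_{\mathcal A_S}$ by inclusion--exclusion over sets $Y$ of cells outside $\gamma_0$. In the partition of $Y\cup\gamma_0$, one polymer $\gamma$ contains $\gamma_0$. By \eqref{e.indep},
\[
\nu(F\mid\mathcal A_S)=\sum_{\gamma\supseteq\gamma_0}u^F_S(\gamma)\,\frac{Z_S(\gamma)}{Z_S},
\]
where
\[
u^F_S(\gamma):=(-1)^{|\gamma\setminus\gamma_0|}\,\nu\bigl(F,\ \text{no cell of $\gamma_0$ is $S$-bad, all cells of $\gamma\setminus\gamma_0$ are $S$-bad}\bigr).
\]
Each term converges, and has absolute value at most $\theta^{-|\gamma_0|}(e\theta)^{|\gamma|}$ by Lemma~\ref{l.weight}. These bounds are summable by \eqref{e.kp}. Dominated convergence completes the proof.
\end{proof}

\section{Nearly perfect colorings of hyperbolic groups}\label{s.iter}

We build the coloring by repeatedly splitting its classes. At scale $m$, there will be about $e^{h(R-m)}$ colors, and each class will be $2(R-4m)$-separated. We then halve $m$. Losing a constant factor at each scale would cost a power of $R$ in total. To avoid this, we keep every class evenly spread, with relative errors that are summable over the scales.

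\subsection{Balanced splitting}

Choose an integer $K_0\ge4(C_1+h+1)/h$, and put $K:=K_0^2$. Take $\sigma,\varepsilon,m_0$ from Proposition~\ref{p.lll}, and let $J:=\lceil4/\varepsilon\rceil$. The greedy algorithm with i.i.d.\ priorities gives an invariant coloring of $V$ with $2\sigma$-separated classes and a finite number $q_0$ of colors. Put $A_1:=A_0q_0$. Finally, enlarge $m_0$ to a power of $2$ that is large in terms of all these constants.

Fix $R\ge4m_0$, and let $m$ be a power of $2$ with $m_0\le m<R/2$. Call a coloring with $q$ colors \dfn{$(A,m)$-balanced} if
\begin{equation}\label{e.bal}
|P\cap B(x,R-j)|\le\frac{A\,e^{h(R-j)}}{q}+16m^3
\end{equation}
for every class $P$, every $x\in V$, and every power of two $j\in[m_0,m]$.

Suppose that an invariant coloring is $(A,m)$-balanced and has $2\rho$-separated classes, where
\[
\rho\ge\rho_m:=\max(R-4m,\sigma).
\]
Let $m^2\le Q\le e^{4hm}$. A \dfn{$Q$-splitting} applies Proposition~\ref{p.lll} independently to each class, with a graph that will be specified, and gives each point the pair of its old and new colors. The result is an invariant coloring with $qQ$ colors.

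We always include the triples $(R-j,N_j,M_j)$, for powers of two $j\in[m_0,m]$, where $N_j$ is the integer part of the right-hand side of \eqref{e.bal} and
\[
M_j:=\Bigl\lceil\Bigl(1+\frac1m\Bigr)\frac{N_j}{Q-K}+m^3\Bigr\rceil .
\]
These radii are allowed because $R\le\rho+4m$. A binomial variable $Y$ with mean $\mu$ satisfies $\EE(1+\eta)^Y\le e^{\eta\mu}\le(1+\eta)^{(1+\eta)\mu}$ for $\eta>0$. Markov's inequality with $\eta=1/m$ gives
\[
\PP\bigl[\Bin\bigl(N_j,1/(Q-K)\bigr)\ge M_j\bigr]\le(1+1/m)^{-m^3}\le2^{-m^2}.
\]
So these triples contribute at most $me^{4hm}2^{-m^2}\le\frac12e^{-C_1m}$ to \eqref{e.small}. Since $Q\ge m^2$,
\[
M_j\le\Bigl(1+\frac2m\Bigr)\frac{A\,e^{h(R-j)}}{qQ}+2m^3 .
\]
Thus the new coloring is $(A',m)$-balanced with $A':=(1+2/m)A$. Because $2m^3=16(m/2)^3$, it is also $(A',m/2)$-balanced when $m>m_0$.

We will start with $A=A_1$ and make at most $J+2$ splittings at each scale. Therefore, at all times,
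\begin{equation}\label{e.A}
A\le A_1\exp\bigl(4(J+2)/m_0\bigr)\le2A_1 .
\end{equation}

\subsection{Descending through the scales}

\begin{proof}[Proof of Theorem~\ref{t.hyp}]
Say that we have \emph{reached scale $m$} if we have an invariant $(A,m)$-balanced coloring whose classes are $2\rho_m$-separated and whose number of colors satisfies
\[
e^{h(R-m)}\le q\le2e^{h(R-m)} .
\]

\paragraph{The first scale.}
Let $m$ be the power of $2$ with $R/4\le m<R/2$, so that $\rho_m=\sigma$. By \eqref{e.growth}, the greedy coloring is $(A_1,m)$-balanced. Split it using the graph without edges and $Q:=\lceil e^{h(R-m)}/q_0\rceil$. This value is allowed because $m<R-m\le3m$. We have reached scale $m$.

Now suppose that we have reached a scale $m>m_0$. We reach $m/2$ in two steps.

\paragraph{Bounding the multiplicity.}
Split using the graph without edges and
\[
Q_1:=\Bigl\lceil\frac{e^{h(R-m/2)}}{q\,m^{2J}}\Bigr\rceil\in[e^{hm/3},e^{hm}].
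\]
By \eqref{e.bal} and \eqref{e.A}, each old class has at most $17m^3$ points in any ball $B(x,R-m)$. We include the extra triple $(R-m,17m^3,K_0)$. Its contribution to \eqref{e.small} is at most
\[
Q_1\bigl(34m^3/Q_1\bigr)^{K_0}\le e^{hm-hmK_0/4}\le\tfrac12e^{-C_1m}.
\]
So the splitting is possible. From now on, each class has at most $K_0$ points in each ball $B(x,R-m)$.

\paragraph{Increasing the separation.}
Make $J$ more splittings, each with $Q=m^2$. Before each one, suppose that the classes are $2\rho$-separated, starting with $\rho=\rho_m$.

If $\rho\le R-2m$, join two points of a class when their distance is at most $2\rho+\varepsilon m$. Condition (b) holds because $\rho+m\le R-m$ and $K=K_0^2$. The new coloring is proper for this graph, so we may increase $\rho$ by $\varepsilon m/2$. If $\rho>R-2m$, use the graph without edges and leave $\rho$ unchanged.

After $J$ splittings, $\rho\ge\max(R-2m,\sigma)=\rho_{m/2}$. The number of colors is $qQ_1m^{2J}$, which lies between $e^{h(R-m/2)}$ and twice that value. We have reached scale $m/2$.

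\paragraph{Conclusion.}
At scale $m_0$, the classes are $2(R-4m_0)$-separated and there are at most $2e^{h(R-m_0)}$ colors. Given any $R\ge0$, apply this to $R+4m_0$. We obtain an invariant coloring with $2R$-separated classes and at most $2e^{3hm_0}e^{hR}$ colors. The theorem follows from \eqref{e.growth}.
\end{proof}

\section{Packing densities}\label{s.appl}

\subsection{Symmetric spaces}

\begin{proof}[Proof of Theorem~\ref{t.sym}]
Let $\Gamma$ be a torsion-free cocompact lattice in $G:=\mathrm{Isom}(X)$ \cite{Borel}, and let $V:=\Gamma\origin$. Suppose that $V$ has a $\Gamma$-invariant random coloring with $q$ colors and $2R$-separated classes. Let $\Pi$ be a uniformly chosen class. Let $g$ be independent and Haar distributed in a fundamental domain for $G/\Gamma$. Then $g\Pi$ is $G$-invariant and $2R$-separated, with intensity $1/(q\,\Vol(\Gamma\backslash X))$. Hence
\begin{equation}\label{e.dens}
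\Delta_X(R)\ge\frac{\Vol(B_R)}{q\,\Vol(\Gamma\backslash X)} .
\end{equation}
In rank one, Theorem~\ref{t.hyp} gives $q\le C\,\Vol(B_R)$ for $R\ge1$. This proves the second assertion.

For the first assertion, let $k$ be the rank of $X$ and $\varrho$ the half-sum of the positive restricted roots, counted with multiplicity. We use three standard facts; see \cite{GV} for the first two and \cite{Kni} for the third.
\begin{itemize}
\item The operator $f\mapsto\int_{B(\cdot,r)}f$ on $L^2(X)$ has norm $\int_{B(\origin,r)}\varphi_0$, where $\varphi_0$ is Harish-Chandra's spherical function.
\item For $H$ in the positive chamber, $\varphi_0(e^H\origin)\le C(1+|H|)^be^{-\langle\varrho,H\rangle}$, and the volume density in polar coordinates is at most $Ce^{2\langle\varrho,H\rangle}$.
\item $\Vol(B_R)\asymp R^{(k-1)/2}e^{2|\varrho|R}$ for $R\ge1$.
\end{itemize}
For $r\ge1$, the operator in the first item thus has norm at most
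\[
Cr^b\int_{|H|\le r}e^{\langle\varrho,H\rangle}\,dH\le Cr^{b+(k-1)/2}e^{|\varrho|r}.
\]

Join distinct points of $V$ at distance at most $2R$, and let $\Lambda$ be the norm of the adjacency operator. Fix $\eta>0$ such that the balls $B(v,\eta)$, $v\in V$, are disjoint. For nonnegative $f\in\ell^2(V)$, test the operator with $r=2R+2\eta$ on $\sum_vf(v)\mathbf 1_{B(v,\eta)}$. This gives
\[
\Lambda\le CR^{b+(k-1)/2}e^{2|\varrho|R}\le CR^b\,\Vol(B_R).
\]
By Theorem~\ref{t.wilf}, we may take $q\le CR^{b+1}\Vol(B_R)$ in \eqref{e.dens}.
\end{proof}

\subsection{Groups with rapid decay}

A finitely generated group has \dfn{rapid decay} with exponent $a$ if convolution by any function $f$ supported in the word ball $B_r$ has norm at most $C(1+r)^a\|f\|_2$ on $\ell^2$. Examples include mapping class groups \cite{BM} and groups acting properly and cocompactly on CAT(0) cube complexes \cite{CR}.

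\begin{cor}[\textsc{Rapid decay}]\label{c.rd}
For every $R\ge1$, such a group has an invariant random coloring with $2R$-separated classes and at most $CR^{a+1}|B_R|$ colors.
\end{cor}

\begin{proof}
We may assume that $R$ is an integer. The Cayley graph with generating set $B_{2R}\setminus\{1\}$ has $\Lambda\le CR^a|B_{2R}|^{1/2}\le CR^a|B_R|$. Apply Theorem~\ref{t.wilf}.
\end{proof}

\subsection{The low-intensity limit}

As in \cite{DCELU}, we may let the nuclei escape to the boundary. By a \dfn{horoball}, we mean a set $\{f<0\}$, where $f$ is a locally uniform limit of functions $d_X(a_n,\cdot)-R_n$ with $R_n\to\infty$.

\begin{cor}[\textsc{Horoball packings}]\label{c.horo}
In the setting of Theorem~\ref{t.hyp}, there is a $\Gamma$-invariant random family of pairwise disjoint horoballs that covers $\origin$ with positive probability.
\end{cor}

\begin{proof}
Let $\Pi_R$ be a uniformly chosen color class. Then $\Xi_R:=\{d_X(a,\cdot)-R\,;\ a\in\Pi_R\}$ is a random closed subset of the locally compact space of $1$-Lipschitz functions on $X$. Let $\Xi$ be a subsequential limit in law as $R\to\infty$, for the Fell topology. Its law is $\Gamma$-invariant. Distinct $f,f'\in\Xi_R$ satisfy $f+f'\ge0$ everywhere. The same is therefore true in $\Xi$, so its horoballs are disjoint.

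Fix a large constant $L$. By \eqref{e.growth}, at least $ce^{hR}$ points of $V$ have distance in $[R-L,R-1]$ from $\origin$. Each belongs to $\Pi_R$ with probability at least $ce^{-hR}$, and at most one does. Hence $\Xi_R$ meets the compact set $\{f\,;\ -L\le f(\origin)\le-1\}$ with probability at least $c^2$. This event is closed, so the bound passes to $\Xi$.
\end{proof}

\section{Future directions}\label{s.open}

Our results leave the following problems open.

\begin{question}[\textsc{Higher rank}]
Does $\Delta_X(R)$ stay bounded away from $0$ when $X$ has rank at least two? If not, what is its order? Our proof of Lemma~\ref{l.cycles} does not survive the presence of flats.
\end{question}

\begin{question}[\textsc{The logarithm}]
Does Theorem~\ref{t.wilf} hold with $O(\Lambda)$ colors?
\end{question}

\begin{question}[\textsc{Periodic packings}]
Suppose that $\Gamma$ in Theorem~\ref{t.hyp} is residually finite. Can the same bound be attained by a coloring that is fixed by a subgroup of finite index? Dense periodic packings enter the proof of the phase transition for hard disks in $\HH_2$ \cite{BMP}.
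\end{question}

\end{document}
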